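\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm (\roman{enumi})}}

\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\LS}{\operatorname{LS}}
\newcommand{\Nilp}{\operatorname{Nilp}}
\newcommand{\Dmod}{\operatorname{D-mod}}
\newcommand{\QCoh}{\operatorname{QCoh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Eu}{\operatorname{Eu}}
\newcommand{\irr}{\mathrm{irr}}
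\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Gd}{\check G}
\newcommand{\g}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bD}{\mathbf D}

\title{A characteristic cycle formula for Hecke eigensheaves of arbitrary reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Hecke eigensheaf of any irreducible local system on a complex curve of genus at least two has the global nilpotent cone, with its scheme multiplicities, as its characteristic cycle. Gaitsgory and Raskin proved this for groups with connected center and expected it in general. Our result holds for every connected reductive group. It also gives the generic ranks of all these eigensheaves.
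\end{abstract}

\section{Introduction}

Hecke eigensheaves link the arithmetic of automorphic forms with the geometry of the Hitchin system. Laumon \cite{Laumon} predicted that their singularities are described by the zero fiber of the Hitchin map. Beilinson and Drinfeld \cite{BD} confirmed this for the eigensheaves which they attached to opers. Since the proof of the geometric Langlands conjecture \cite{GR1,CCGR,GR5}, an eigensheaf is available for every irreducible local system. The aim of this paper is to compute the characteristic cycles of all of them.

Let $X$ be a smooth connected projective curve over $\C$ of genus $g\geq 2$. Let $G$ be a connected reductive group and $\Gd$ its Langlands dual. We denote by $\Nilp\subset T^*\Bun_G$ the scheme-theoretic zero fiber of the Hitchin map. Its cycle $[\Nilp]$ counts each irreducible component with the length of the generic local ring, computed on smooth charts. For an irreducible $\Gd$-local system $\sigma$ on $X$, let $\cF_\sigma$ be the Hecke eigensheaf on $\Bun_G$ defined in \cite[Section 6.1]{GR1} (see Section \ref{sec:pre}). Our main result is the following.

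\begin{theorem}\label{thm:main}
For every connected reductive group $G$ and every irreducible $\Gd$-local system $\sigma$ on $X$, we have
\begin{equation}\label{eq:main}
CC(\cF_\sigma)=[\Nilp].
\end{equation}
\end{theorem}

Gaitsgory and Raskin \cite[Section 6]{GR1} proved \eqref{eq:main} when $\sigma$ lies in the component of the trivial local system, by deforming $\sigma$ to an oper. This covers all $\sigma$ when the center of $G$ is connected. They expected that the hypothesis on the center can be removed. The difficulty is that the other components contain no opers. Very recently Rayan \cite{Rayan} settled the case of the central quotients of $SL_n$. He computes the coefficients at generically regular nilpotent Higgs fields, and recovers the others from cuspidality by a local index argument. For semisimple groups he also proposes an approach by localization at the critical level, conditional on a filtered comparison \cite[Appendix B, Hypothesis B.4]{Rayan}. We too work at the critical level, but we do not use that hypothesis. Theorem \ref{thm:main} is new, for example, for the simply connected groups of types $B$, $C$, $D$, $E_6$ and $E_7$ which are not of type $A$.

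Our proof is uniform in $G$ and evaluates only one coefficient of the cycle. In Section \ref{sec:hitchin}, we repeat the quantization of Beilinson and Drinfeld with coefficients in the vector bundle attached to a representation $E$ of $G$. This gives a holonomic D-module whose characteristic cycle is $\dim E\cdot[\Nilp]$, and the center of $G$ can be made to act on it by any prescribed character. In Section \ref{sec:cusp}, we show by a weight estimate for a torus action that this module is cuspidal when $E$ is minuscule. Its composition factors are therefore summands of eigensheaves. We do not need to know which summands occur. In Section \ref{sec:proof}, we apply a virtual Hecke operator which replaces each summand by a multiple of the whole eigensheaf. Kashiwara's index formula in terms of Euler obstructions shows that this operation does not change the cycle.

Hecke operators on Euler functions, and the normalization at the Kostant point by the index theorem of F{\ae}rgeman and Raskin \cite{FR}, are also used in \cite[Section 2.3]{Rayan}. Our weight estimate is similar in spirit to those of Teleman \cite{Teleman}. As an application, we obtain the generic rank of $\cF_\sigma$ for all $G$ and $\sigma$ (Corollary \ref{cor:rank}).

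\section{Preliminary notions and known results}\label{sec:pre}

This section fixes the notation and collects the results which we quote. We use left D-modules, and we pull them back to smooth charts as $\cO$-modules. We write $\omega$ for the canonical bundle of $X$ and fix two distinct points $x,y\in X$. The connected components $\Bun_G^\delta$ of $\Bun_G$ are indexed by $\delta\in\pi_1(G)$. For a function, a cycle or a D-module on $\Bun_G$, a superscript $\delta$ denotes its restriction to $\Bun_G^\delta$, extended by zero.

We also fix a square root of $\omega$. It identifies the half-twisted D-modules of \cite{GR1} with ordinary ones. Under this identification, the kernels of the Hecke and constant term functors change only by shifts and by local systems of rank one and order two, which come from the adjoint group.

\subsection{Euler obstructions and Hecke functors}

\begin{definition}
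Let $\cF$ be a locally bounded regular holonomic complex on a smooth variety or stack. Its Euler function $\chi(\cF)$ is the constructible function whose value at a point is the Euler characteristic of the stalk of the solution complex of $\cF$.
\end{definition}

\begin{theorem}[\cite{Kashiwara}]\label{thm:index}
Let $\cF$ be as above on a smooth variety $U$, and write $CC(\cF)=\sum_Y m_Y[\overline{T^*_{Y_{\rm reg}}U}]$, where $Y$ runs over irreducible closed subvarieties. Then
\begin{equation}
\chi(\cF)=\sum_Y(-1)^{\operatorname{codim}Y}m_Y\Eu_Y,
\end{equation}
where $\Eu_Y$ is the local Euler obstruction of $Y$.
\end{theorem}

The functions $\Eu_Y$ are linearly independent. Hence, on $\Bun_G$, a linear relation holds among characteristic cycles if and only if it holds among the corresponding Euler functions. We denote by $\nu$ the constructible function which corresponds to $[\Nilp]$.

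For a finite-dimensional representation $V$ of $\Gd$, let $H_V$ be the Hecke functor at $x$. If $V$ is irreducible, $H_V$ translates the set $\pi_1(G)=X^*(Z(\Gd))$ of components by the central character of $V$, up to a fixed sign.

\begin{lemma}\label{lem:hecke}
There is a linear operator $T_V$ on constructible functions on $\Bun_G$ such that $\chi(H_V\cF)=T_V\chi(\cF)$ for every locally bounded regular holonomic complex $\cF$.
\end{lemma}

\begin{proof}
On solution complexes, $H_V$ is the pullback to the Hecke stack, followed by the tensor product with a fixed constructible kernel and by a direct image. This direct image is representable and proper on the support of the kernel. By proper base change, the value of $\chi(H_V\cF)$ at a point is the Euler integral, over the fiber, of the product of $\chi(\cF)$ and the Euler function of the kernel. This integral defines $T_V$.
\end{proof}

\subsection{The Hitchin system and its quantization}

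In this subsection $G$ is semisimple. Let $O_y$ be the completed local ring of $X$ at $y$ and $F_y$ its fraction field. Let $K_n$ be the group of points of $G$ over the divisor $ny$, with Lie algebra $\fk_n$. Given a quasi-compact open substack of $\Bun_G$, the stack $U$ of its bundles with a trivialization along $ny$ is a smooth scheme for large $n$. It is a $K_n$-torsor over the given substack. We call $U$ a \emph{chart of level $n$}. If $\mu\colon T^*U\to\fk_n^*$ is the moment map, then $\mu^{-1}(0)$ is the pullback of $T^*\Bun_G$ to $U$.

Let $d_1,\dots,d_r$ be the degrees of the basic invariant polynomials on $\g$. The Hitchin base $B=\bigoplus_iH^0(X,\omega^{d_i})$ has dimension $N=(g-1)\dim G$.

\begin{theorem}[{\cite[Sections 2.1, 2.2]{BD}, \cite{Ginzburg}}]\label{thm:flat}
On each chart, the components of $\mu$ form a regular sequence, the Hitchin map $\mu^{-1}(0)\to B$ is flat, and its zero fiber is Lagrangian in $T^*U$.
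\end{theorem}

Let $\widehat\g$ be the central extension of $\g(F_y)$ of critical level. Let $U'$ be its enveloping algebra with the central generator set equal to $1$. We put
\begin{equation}
\fz=\bigl(U'/U'\g(O_y)\bigr)^{G(O_y)}.
\end{equation}
This is an algebra, filtered by the Poincar\'e--Birkhoff--Witt degree. Finally, let $\widehat\Bun_G$ be the moduli space of $G$-bundles with a trivialization on the formal disc at $y$.

\begin{theorem}[{\cite{FF}, \cite[Sections 2.5--2.7]{BD}}]\label{thm:FF}
\begin{enumerate}
\item The canonical bundle of $\Bun_G$ has a square root $\cL$. The algebra $U'$ acts on the pullback of $\cL$ to $\widehat\Bun_G$. This action lifts the action of $\g(F_y)$ by vector fields and extends the natural action of $\g(O_y)$.
\item The algebra $\fz$ is commutative. Moreover $\gr\fz$ is the algebra of $G(O_y)$-invariant polynomial functions on the space of Higgs fields on the formal disc at $y$.
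\end{enumerate}
\end{theorem}

\subsection{The geometric Langlands equivalence}

Now $G$ is reductive again. Let $\LS$ be the stack of de Rham $\Gd$-local systems on $X$ and $\LS^{\irr}$ its open substack of irreducible ones. A representation $V$ of $\Gd$ gives a tautological vector bundle $V_x$ on $\LS$.

For a parabolic subgroup $P$ with Levi quotient $L$, consider the maps $p\colon\Bun_P\to\Bun_G$ and $q\colon\Bun_P\to\Bun_L$. An object $\cF$ of the derived category $\Dmod(\Bun_G)$ is \emph{cuspidal} if $q_*p^!\cF=0$ for every $P\neq G$. We denote by $\bD\subset\Dmod(\Bun_G)$ the full subcategory of objects with singular support in $\Nilp$.

\begin{theorem}[\cite{GR1,CCGR,GR5,AGKRRV}]\label{thm:GLC}
There is an equivalence $\mathbb L_G$ from $\Dmod(\Bun_G)$ to the category of ind-coherent sheaves on $\LS$ with nilpotent singular support. It has the following properties.
\begin{enumerate}
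\item It carries $H_V$ to the tensor product with $V_x$. It carries objects supported on $\Bun_G^0$ to those on which $Z(\Gd)$ acts trivially, and conversely.
\item It identifies the category of cuspidal objects with $\QCoh(\LS^{\irr})$.
\item We have $\bD=\bigoplus_\sigma\bD_\sigma$, where $\sigma$ runs over the isomorphism classes of semisimple local systems. The summand $\bD_\sigma$ corresponds to the sheaves supported set-theoretically on the locus of local systems with semisimplification $\sigma$.
\end{enumerate}
\end{theorem}

By (ii) and (iii), the cuspidal objects of $\bD$ form the direct summand $\bD_{\irr}=\bigoplus_{\sigma\text{ irreducible}}\bD_\sigma$.

Let $\sigma$ be irreducible. We regard its automorphism group $S_\sigma$ as a subgroup of $\Gd$ by trivializing the fiber at $x$. Then
\begin{equation}
\Gamma_\sigma=S_\sigma/Z(\Gd)
\end{equation}
is a finite subgroup of the adjoint group $\Gd_{\rm ad}$. Let $i_\sigma\colon BS_\sigma\to\LS$ be the natural map. For a representation $W$ of $S_\sigma$, we set $\cF_{\sigma,W}=\mathbb L_G^{-1}(i_{\sigma*}W)$, with the cohomological shift of \cite[Section 6.1.1]{GR1}. These objects generate $\bD_\sigma$ under shifts and colimits. The eigensheaf $\cF_\sigma$ is the object attached to the regular representation of $S_\sigma$. From Theorem \ref{thm:GLC} (i) we get
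\begin{equation}\label{eq:tensor}
H_V\cF_{\sigma,W}\simeq\cF_{\sigma,V\otimes W},\qquad
H_V\cF_\sigma\simeq\cF_\sigma^{\oplus\dim V},\qquad
\cF_\sigma^0\simeq\cF_{\sigma,\C[\Gamma_\sigma]}.
\end{equation}

\begin{theorem}\label{thm:GR}
\begin{enumerate}
\item {\rm\cite[Theorem 6.1.3]{GR1}} If $\sigma$ and $W$ are irreducible, then $\cF_{\sigma,W}$ is a simple regular holonomic D-module with singular support in $\Nilp$.
\item {\rm\cite[Theorems 6.2.2, 6.2.3]{GR1}} The cycle $CC(\cF_\sigma)$ is the same for all irreducible $\sigma$ in one irreducible component of $\LS$. There is an irreducible $\sigma_0$ with $CC(\cF_{\sigma_0})=[\Nilp]$.
\item {\rm\cite[Theorem 6.1.2.1]{FR}, \cite[Section 2.3]{Rayan}} The component $\Lambda$ of $\Nilp$ through the Kostant point lies over $\Bun_G^0$. Its multiplicity in $CC(\cF_\sigma)$ is $1$ for every irreducible $\sigma$.
\end{enumerate}
\end{theorem}

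Part (iii) holds because the first Whittaker coefficient of $\cF_\sigma$ is one-dimensional, and by \cite{FR} its Euler characteristic is, up to sign, the multiplicity along $\Lambda$. We shall need two further facts.

\begin{theorem}\label{thm:misc}
\begin{enumerate}
\item {\rm\cite[Section 1.4]{DG}} There is a quasi-compact open substack of $\Bun_G^0$ on which every non-zero cuspidal object supported on $\Bun_G^0$ is non-zero.
\item {\rm\cite{Li}} For a connected complex semisimple group $H$, the representation variety $\Hom(\pi_1(X),H)$ has $|\pi_1(H)|$ irreducible components.
\end{enumerate}
\end{theorem}

\section{Quantized Hitchin systems with coefficients}\label{sec:hitchin}

In this section $G$ is semisimple. We construct holonomic D-modules whose characteristic cycles are multiples of $[\Nilp]$.

Let $E$ be a non-zero finite-dimensional representation of $G$. Let $E_x$ be the vector bundle on $\Bun_G$ whose fiber at $\cP$ is the fiber at $x$ of the associated bundle $E_\cP$. We set
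\begin{equation}
\cE=\cL^{-1}\otimes E_x,
\end{equation}
and use the same letter for its pullbacks. On a chart $U$ of level $n$, we identify $\cD_U\otimes\cE$ with the sheaf of differential operators $\cE^\vee\to\cO_U$. The Lie algebra $\fk_n$ acts on $\cE^\vee$ by Lie derivatives. By composition it acts on $\cD_U\otimes\cE$ from the right. Consider the Chevalley--Eilenberg complex
\begin{equation}\label{eq:CE}
C_k=\cD_U\otimes\cE\otimes\textstyle\bigwedge^k\fk_n\qquad(0\leq k\leq\dim\fk_n).
\end{equation}
It is a complex of $\cD_U$-modules, and $K_n$ acts on it, by the adjoint action on the last factor.

\begin{definition}
We set $M_U=H_0(C_\bullet)=(\cD_U\otimes\cE)/(\cD_U\otimes\cE)\fk_n$, filtered by the order of operators.
\end{definition}

The derivative of the $K_n$-action sends an operator $\varphi$ to $\xi\circ\varphi-\varphi\circ\xi$ for $\xi\in\fk_n$. In $M_U$ this equals $\xi\circ\varphi$, so $M_U$ is strongly $K_n$-equivariant. The modules $M_U$ are compatible with the change of charts, and they define a filtered D-module $M$ on $\Bun_G$.

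\begin{lemma}\label{lem:resolution}
The complex $C_\bullet$ is a resolution of $M_U$, and $\gr M_U\simeq\cO_{\mu^{-1}(0)}\otimes\cE$.
\end{lemma}

\begin{proof}
Filter $C_k$ by the order plus $k$. The Lie derivative along $\xi$ has the scalar symbol $\langle\mu,\xi\rangle$. So $\gr C_\bullet$ is the Koszul complex of $\mu$ on $\cO_{T^*U}\otimes\cE$. By Theorem \ref{thm:flat} it is exact in positive degrees. Since the filtration is exhaustive and bounded below, both assertions follow.
\end{proof}

A section of $\omega^{d_i}$ is determined by its Taylor expansion at $y$. Therefore we can choose linear coordinates $h_1,\dots,h_N$ on $B$ among the Taylor coefficients at $y$ of the components. We regard $h_j$ as a function on $T^*\Bun_G$. It is homogeneous along the fibers, of some degree $e_j\in\{d_1,\dots,d_r\}$.

\begin{lemma}\label{lem:operators}
There are commuting endomorphisms $a_1,\dots,a_N$ of the D-module $M$ such that $a_j$ raises the filtration by at most $e_j$ and acts on $\gr M$ as multiplication by $h_j$.
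\end{lemma}

\begin{proof}
We follow the construction of \cite[Sections 1.2, 2.7]{BD}, with $\cL$ replaced by $\cE^\vee=\cL\otimes E_x^\vee$. The loop group $G(F_y)$ acts on $\widehat\Bun_G$ by regluing at $y$. This does not change a bundle on $X\setminus\{y\}$. Since $x\neq y$, the pullback of $E_x$ to $\widehat\Bun_G$ is $G(F_y)$-equivariant. By Theorem \ref{thm:FF} (i), the algebra $U'$ then acts on the pullback of $\cE^\vee$. Elements of $\widehat\g$ act by first order operators with scalar symbols.

The pullback of $M$ to $\widehat\Bun_G$ is the module of differential operators $\varphi\colon\cE^\vee\to\cO$, modulo the operators $\varphi\circ\xi$ with $\xi\in\g(O_y)$. For $a\in\fz$, choose a lift $\widetilde a\in U'$ and consider
\begin{equation}
\varphi\longmapsto\varphi\circ\widetilde a.
\end{equation}
The invariance of $a$ gives $\g(O_y)\widetilde a\subset U'\g(O_y)$, so this map is defined on the quotient. There it does not depend on the lift. It is $\cD$-linear and commutes with $G(O_y)$, and hence it descends to $M$. The resulting endomorphisms commute, because $\fz$ is commutative.

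Suppose that $a$ has degree $e$. Then its action raises the filtration by at most $e$. Since the symbols of the elements of $\widehat\g$ are scalar, $a$ acts on $\gr M$ as multiplication by a function. Up to sign, this function is the symbol of $a$ evaluated on the restriction of a Higgs field to the disc at $y$. By Theorem \ref{thm:FF} (ii), every $h_j$ arises in this way from an element of degree $e_j$.
\end{proof}

\begin{definition}
We set $M^{(j)}=M/(a_1M+\dots+a_jM)$ for $0\leq j\leq N$, and $\cM_E=M^{(N)}$.
\end{definition}

\begin{proposition}\label{prp:cycle}
For $1\leq j\leq N$ we have an exact sequence
\begin{equation}\label{eq:koszul}
0\longrightarrow M^{(j-1)}\overset{a_j}{\longrightarrow}M^{(j-1)}\longrightarrow M^{(j)}\longrightarrow0.
\end{equation}
The D-module $\cM_E$ is holonomic, and $CC(\cM_E)=\dim E\cdot[\Nilp]$.
\end{proposition}

\begin{proof}
We show by induction on $j$ that, on each chart,
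\begin{equation}
\gr M^{(j)}\simeq\bigl(\cO_{\mu^{-1}(0)}/(h_1,\dots,h_j)\bigr)\otimes\cE.
\end{equation}
The case $j=0$ is Lemma \ref{lem:resolution}. The endomorphism $a_j$ acts on $M^{(j-1)}$, as it commutes with $a_1,\dots,a_{j-1}$. By the flatness of the Hitchin map, $h_j$ is injective on $\gr M^{(j-1)}$. So $a_j$ is injective and strict for the filtration. This gives \eqref{eq:koszul} and the induction step.

For $j=N$ we get a good filtration with $\gr\cM_E\simeq\cO_{\Nilp}\otimes\cE$. Since $\Nilp$ is Lagrangian and $\cE$ is locally free of rank $\dim E$, the last assertion follows.
\end{proof}

\begin{remark}
For the trivial representation, $\cM_E$ is the D-module of Beilinson and Drinfeld. In general it is closely related to the localization of a Weyl module at the critical level, and so to the opers with a monodromy-free singularity at $x$ studied by Frenkel and Gaitsgory \cite{FG}. We will not use this relation.
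\end{remark}

\section{Vanishing of constant terms}\label{sec:cusp}

In this section, we prove that $\cM_E$ is cuspidal when the weights of $E$ are small. We fix a maximal torus and a Borel subgroup, and denote by $\rho$ the half sum of the positive roots.

\subsection{The case of semisimple groups}

\begin{theorem}\label{thm:cusp}
Let $G$ be semisimple. Assume that
\begin{equation}\label{eq:small}
\langle\lambda,\gamma\rangle<(g-1)\langle2\rho,\gamma\rangle
\end{equation}
for every weight $\lambda$ of $E$ and every non-zero dominant cocharacter $\gamma$. Then $\cM_E$ is cuspidal.
\end{theorem}

\begin{proof}
Let $P\neq G$ be a standard parabolic subgroup. It is defined by a non-zero dominant cocharacter $\gamma$. Write $\g=\bigoplus_j\g_j$ for the decomposition into weight spaces of $\gamma$. The Levi subgroup $L$ has Lie algebra $\g_0$, and the unipotent radical $N_P$ has Lie algebra $\fn=\bigoplus_{j>0}\g_j$.

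The complex $q_*p^!\cM_E$ has holonomic cohomology sheaves. So it suffices to show that its $!$-fiber at each $\C$-point $\cQ$ of $\Bun_L$ is zero. By base change, this fiber is the de Rham cohomology of the stack $\cY=q^{-1}(\cQ)$ with coefficients in $p^!\cM_E$. By \eqref{eq:koszul}, it is enough to prove
\begin{equation}\label{eq:goal}
R\Gamma_{\dR}(\cY,p^!M)=0.
\end{equation}

\medskip\noindent\emph{Step 1: a torus action on a chart.}
Let $\g_{j,\cQ}$ be the vector bundle on $X$ associated with $\cQ$ and $\g_j$. Let $r_j$ be its rank and $b_j$ its degree. The Killing form gives $r_{-j}=r_j$ and $b_{-j}=-b_j$. We set
\begin{equation}
s=\sum_{j>0}jr_j=\langle2\rho,\gamma\rangle,\qquad b=\sum_{j>0}jb_j.
\end{equation}
Choose a quasi-compact open substack of $\Bun_G$ containing the image of $\cY$. Let $U$ be a chart of level $n$ over it, where $n$ is so large that
\begin{equation}\label{eq:H0}
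H^0(X,\g_{j,\cQ}(-ny))=0\qquad\text{for all }j.
\end{equation}
Fix a trivialization of $\cQ$ along $ny$. Let $Y$ classify the points $\cP$ of $\cY$ together with a trivialization of the $P$-bundle $\cP$ along $ny$ which lifts the fixed one. Extension of the structure group gives a map $f\colon Y\to U$.

We let $\Gm$ act on $U$ through $\gamma\colon\Gm\to G\subset K_n$. It also acts on $Y$, by changing both the trivialization and the identification with $\cQ$ by $\gamma(t)$. The map $f$ is equivariant. The $P$-bundle induced from $\cQ$ gives a fixed point $o\in Y$. On tangent spaces and on fibers of bundles pulled back from $\Bun_G$, the action at $o$ and $f(o)$ is that of the automorphism $\gamma(t)$ of $\cQ$.

Filter $N_P$ by the weights of $\gamma$. The successive quotients are the vector groups $\g_j$ with $j>0$. By \eqref{eq:H0}, $Y$ is an iterated torsor under the vector spaces $H^1(X,\g_{j,\cQ}(-ny))$. Over an affine base, such torsors are $\Gm$-equivariantly trivial. Hence we have an equivariant isomorphism
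\begin{equation}\label{eq:Y}
Y\simeq\bigoplus_{j>0}H^1(X,\g_{j,\cQ}(-ny)),
\end{equation}
where $\Gm$ acts on the $j$-th summand with weight $j$. In particular, all weights of $\cO(Y)$ are $\leq0$. By the graded Nakayama lemma, we obtain the following.
\begin{quote}
$(*)$ The weights on the global sections of an equivariant vector bundle on $Y$ are at most the largest weight on its fiber at $o$.
\end{quote}

At a point $\cP\in Y$, the differential of $f$ is the map
\begin{equation}
H^1(X,\fn_\cP(-ny))\longrightarrow H^1(X,\g_\cP(-ny)).
\end{equation}
It is injective, since $H^0(X,(\g/\fn)_\cP(-ny))=0$ by \eqref{eq:H0}. So $\cN=f^*T_U/T_Y$ is a vector bundle. Its fiber at $o$ is $\bigoplus_{j\leq0}H^1(X,\g_{j,\cQ}(-ny))$, whose weights are $\leq0$.

The map $Y\to\cY$ is a torsor under a unipotent group, so it does not change de Rham cohomology. The terms of \eqref{eq:CE} are flat over $\cO_U$. By Lemma \ref{lem:resolution}, the left hand side of \eqref{eq:goal} is therefore computed, up to a shift, by the total complex
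\begin{equation}
A=\Gamma(Y,\Omega_Y^\bullet\otimes f^*C_\bullet).
\end{equation}
The group $\Gm$ acts on $A$, and $A$ is the direct sum of its weight subcomplexes.

\medskip\noindent\emph{Step 2: the non-zero weights.}
The module $M_U$ is strongly equivariant. So are the cohomology sheaves of its derived pullback $f^*C_\bullet$. On the de Rham complex of a strongly equivariant module, the Lie algebra of $\Gm$ acts by the Lie derivative, which is homotopic to zero by Cartan's formula. By the spectral sequence of the bounded double complex, the subcomplexes of $A$ of non-zero weight are acyclic.

\medskip\noindent\emph{Step 3: the weight zero.}
Fix $k$, and filter the de Rham complex of $f^*C_k$ in the usual way by the order of operators. The associated graded complex is the Koszul complex of the subbundle $T_Y\subset f^*T_U$. Its only cohomology sheaf is
\begin{equation}\label{eq:graded}
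\omega_Y\otimes\Sym\cN\otimes f^*(\cL^{-1}\otimes E_x)\otimes\textstyle\bigwedge^k\fk_n.
\end{equation}
Let us bound the weights of each factor at $o$.
\begin{enumerate}
\item By Riemann--Roch, the $j$-th summand of \eqref{eq:Y} has dimension $r_j(n+g-1)-b_j$. So $\omega_Y$ has weight $-(n+g-1)s+b$.
\item The weights of $\Sym\cN$ are $\leq0$.
\item The fiber of the canonical bundle of $\Bun_G$ is $\det R\Gamma(X,\g_\cQ)$. Its weight is $\sum_jj(b_j+r_j(1-g))=2b$. So $\cL^{-1}$ has weight $-b$.
\item The weights of $E_x$ are the numbers $\langle\lambda,\gamma\rangle$, where $\lambda$ is a weight of $E$.
\item Since $\fk_n$ is a sum of $n$ copies of $\g$ as a $\Gm$-module, the weights of $\bigwedge^k\fk_n$ are $\leq ns$.
\end{enumerate}
In the sum, the terms involving $n$ and $b$ cancel. By $(*)$ and \eqref{eq:small}, every weight on the global sections of \eqref{eq:graded} is at most
\begin{equation}
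-(g-1)s+\max_\lambda\langle\lambda,\gamma\rangle<0.
\end{equation}
The variety $Y$ is affine, and the filtration is exhaustive and bounded below. It follows that the weight zero part of $\Gamma(Y,\Omega_Y^\bullet\otimes f^*C_k)$ is acyclic for each $k$. Hence the weight zero part of $A$ is acyclic. Together with Step 2, this proves \eqref{eq:goal}.
\end{proof}

\subsection{The case of reductive groups}

Let $G$ be reductive. Since $Z(G)$ is diagonalizable, we can choose a finite subgroup $Z$ with $Z(G)=Z(G)^\circ\times Z$. The group $Z$ acts by automorphisms on every $G$-bundle, and so on every object of $\Dmod(\Bun_G)$.

\begin{proposition}\label{prp:exists}
For every character $\kappa$ of $Z$, there are an integer $d\geq1$ and a cuspidal holonomic D-module $\cM$ supported on $\Bun_G^0$ such that $Z$ acts on $\cM$ by $\kappa$ and
\begin{equation}\label{eq:dNilp}
CC(\cM)=d\,[\Nilp]^0.
\end{equation}
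\end{proposition}

\begin{proof}
The group $G'=G/Z(G)^\circ$ is semisimple, and its center is identified with $Z$. Each character of $Z$ is the central character of an irreducible representation $E$ of $G'$ whose highest weight $\lambda_0$ is zero or minuscule on every simple factor. Then $\lambda_0$ takes the value $0$ or $1$ on each simple coroot, so $\rho-\lambda_0$ is dominant. For a weight $\lambda$ of $E$ and a non-zero dominant cocharacter $\gamma$ of $G'$, we get
\begin{equation}
\langle\lambda,\gamma\rangle\leq\langle\lambda_0,\gamma\rangle\leq\langle\rho,\gamma\rangle<(2g-2)\langle\rho,\gamma\rangle.
\end{equation}
By Theorem \ref{thm:cusp}, the module $\cM_E$ on $\Bun_{G'}$ is cuspidal.

On a chart, $\cM_E$ is a quotient of $\cD_U\otimes\cL^{-1}\otimes E_x$, and $Z$ acts trivially on $U$. On $\Bun_{G'}^0$, the group $Z$ therefore acts on $\cM_E$ by the product of the central character of $E$ and a character which is independent of $E$. We choose $E$ so that this product is $\kappa$.

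Let $\cM$ be the pullback of $\cM_E$ by the smooth map $\Bun_G^0\to\Bun_{G'}$. The parabolic subgroups of $G$ and $G'$ correspond to each other and have the same unipotent radicals. So the fibers of the maps $q$ for $G$ and $G'$ are the same, and $\cM$ is cuspidal by base change. The Hitchin map of $G$ is the product of that of $G'$ and the linear projection to the central part of the Higgs field. Hence the scheme $\Nilp$ for $G$ is the pullback of that for $G'$. Now Proposition \ref{prp:cycle} gives \eqref{eq:dNilp} with $d=\dim E$.
\end{proof}

\section{Characteristic cycles of Hecke eigensheaves}\label{sec:proof}

In this section $G$ is reductive. We decompose the modules of Proposition \ref{prp:exists} and deduce Theorem \ref{thm:main}.

\begin{lemma}\label{lem:factors}
Let $\cM$ be a cuspidal holonomic D-module supported on $\Bun_G^0$, with singular support in $\Nilp$. Then $\cM$ has finite length. Its composition factors are of the form $\cF_{\sigma,W}$, where $\sigma$ is irreducible and $W$ is an irreducible representation of $\Gamma_\sigma$.
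\end{lemma}

\begin{proof}
We have $\cM\in\bD_{\irr}$. A submodule of $\cM$ belongs to $\bD$. Its component in the complement of $\bD_{\irr}$ has no non-zero map to $\cM$, so it vanishes. Thus all submodules of $\cM$, and then all subquotients, belong to $\bD_{\irr}$. In particular they are cuspidal. By Theorem \ref{thm:misc} (i), a strictly increasing chain of submodules remains strictly increasing on a fixed quasi-compact open substack. There $\cM$ has finite length, because it is holonomic. Hence $\cM$ has finite length.

A composition factor is indecomposable, so it lies in $\bD_\sigma$ for one irreducible $\sigma$. Consider the objects such that every simple subquotient of every cohomology sheaf is of the form $\cF_{\sigma,W}$ with $W$ irreducible. This class is stable under shifts, cones and direct sums. By Theorem \ref{thm:GR} (i) it contains the generators of $\bD_\sigma$, and hence all of $\bD_\sigma$. So our composition factor is some $\cF_{\sigma,W}$. As it is supported on $\Bun_G^0$, the group $Z(\Gd)$ acts trivially on $W$.
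\end{proof}

For such a module $\cM$, we obtain a finite set $\Sigma$ of irreducible local systems and non-zero representations $W_\sigma$ of $\Gamma_\sigma$ $(\sigma\in\Sigma)$ such that $\cM$ and $\bigoplus_{\sigma\in\Sigma}\cF_{\sigma,W_\sigma}$ have the same composition factors. In particular, $\cM$ is regular. The next proposition allows us to replace each $W_\sigma$ by a multiple of the regular representation.

\begin{proposition}\label{prp:average}
In this situation, assume that $CC(\cM)=d\,[\Nilp]^0$. Then
\begin{equation}\label{eq:average}
\sum_{\sigma\in\Sigma}\frac{\dim W_\sigma}{|\Gamma_\sigma|}\,CC(\cF_\sigma)^0=d\,[\Nilp]^0.
\end{equation}
\end{proposition}

\begin{proof}
By Theorems \ref{thm:index} and \ref{thm:GR} (ii), we have $\nu=\chi(\cF_{\sigma_0})$. So \eqref{eq:tensor} and Lemma \ref{lem:hecke} give
\begin{equation}\label{eq:eigen}
T_V\nu=\dim V\cdot\nu
\end{equation}
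for every representation $V$ of $\Gd$. Suppose that $V$ is a representation of $\Gd_{\rm ad}$. Then $H_V$ preserves each component of $\Bun_G$, and $T_V\nu^0=\dim V\cdot\nu^0$. By our assumption we have $\sum_\sigma\chi(\cF_{\sigma,W_\sigma})=d\,\nu^0$. Applying $T_V$ to this equality, we obtain
\begin{equation}\label{eq:linear}
\sum_{\sigma\in\Sigma}\chi(\cF_{\sigma,V\otimes W_\sigma})=d\,\dim V\cdot\nu^0.
\end{equation}
Both sides are additive in $V$. So \eqref{eq:linear} extends linearly to the complexified representation ring of $\Gd_{\rm ad}$. Through characters, this is the ring of regular class functions on $\Gd_{\rm ad}$.

The union of the groups $\Gamma_\sigma$ $(\sigma\in\Sigma)$ is a finite set of semisimple elements. Regular class functions separate semisimple conjugacy classes. Hence there is a virtual representation $V$, with complex coefficients, whose character is $1$ at the identity and $0$ at every other element of this set. Then $\dim V=1$. Comparing characters, we find
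\begin{equation}
V\otimes W_\sigma=\frac{\dim W_\sigma}{|\Gamma_\sigma|}\,\C[\Gamma_\sigma]
\end{equation}
in the complexified representation ring of $\Gamma_\sigma$. We substitute this into \eqref{eq:linear} and use $\cF_{\sigma,\C[\Gamma_\sigma]}\simeq\cF_\sigma^0$. Theorem \ref{thm:index} turns the result into \eqref{eq:average}.
\end{proof}

It remains to show that the cycles $CC(\cF_\sigma)$ in \eqref{eq:average} are all equal, and that every component of $\LS^{\irr}$ is reached. For this we use the action of $Z$.

\begin{lemma}\label{lem:components}
There is a decomposition $\LS^{\irr}=\bigsqcup_\kappa\LS_\kappa$ into open and closed substacks, indexed by the characters $\kappa$ of $Z$, with the following properties.
\begin{enumerate}
\item If $\sigma\in\LS_\kappa$, then $Z$ acts on $\cF_{\sigma,W}$ by $\kappa$ for every irreducible $W$.
\item Each $\LS_\kappa$ is contained in one irreducible component of $\LS$.
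\end{enumerate}
\end{lemma}

\begin{proof}
The action of $Z$ on the identity functor decomposes $\Dmod(\Bun_G)$ into a direct sum of categories indexed by $\kappa$. The group $Z$ also acts by automorphisms on all points of the Hecke stack, compatibly with both projections. It acts trivially on the kernels of the Hecke functors, since they come from the adjoint group. So the functors $H_V$ preserve each summand.

By Theorem \ref{thm:GLC}, we get a decomposition $\QCoh(\LS^{\irr})=\bigoplus_\kappa\mathbf Q_\kappa$ whose summands are stable under the tensor product with every $V_x$. The corresponding decomposition of the structure sheaf is given by orthogonal idempotent functions. They define open and closed substacks $\LS_\kappa$ with $\cO_{\LS_\kappa}\in\mathbf Q_\kappa$.

Let $\sigma\in\LS_\kappa$ and let $W$ be irreducible. Choose a representation $V$ of $\Gd$ whose restriction to $S_\sigma$ contains $W$. Then there is a non-zero morphism $V_x\otimes\cO_{\LS_\kappa}\to i_{\sigma*}W$. Since $\cF_{\sigma,W}$ is simple, $i_{\sigma*}W$ lies in a single summand. This summand must be $\mathbf Q_\kappa$, which proves (i).

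For (ii), let $\Gd_{\rm der}$ be the derived group of $\Gd$. As $\Gd=\Gd_{\rm der}\cdot Z(\Gd)^\circ$, and commutators do not see central factors, the multiplication map
\begin{equation}
\Hom(\pi_1(X),\Gd_{\rm der})\times\Hom(\pi_1(X),Z(\Gd)^\circ)\longrightarrow\Hom(\pi_1(X),\Gd)
\end{equation}
is surjective. The second factor is a torus. By Theorem \ref{thm:misc} (ii), the target has at most $|\pi_1(\Gd_{\rm der})|$ irreducible components. The group $\pi_1(\Gd_{\rm der})$ is the torsion subgroup of $\pi_1(\Gd)=X^*(Z(G))$, so its order is $|Z|$. The Riemann--Hilbert correspondence is an analytic isomorphism and so preserves irreducible components. Thus $\LS$ has at most $|Z|$ irreducible components.

On the other hand, all the $|Z|$ substacks $\LS_\kappa$ are non-empty, by Proposition \ref{prp:exists}, Lemma \ref{lem:factors} and (i). An irreducible component of $\LS$ meets at most one of them. Hence each of them meets exactly one irreducible component.
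\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\sigma$ be irreducible, say $\sigma\in\LS_\kappa$. Take the module $\cM$ given by Proposition \ref{prp:exists} for this $\kappa$, and define $\Sigma$ and $W_\tau$ $(\tau\in\Sigma)$ as above. The group $Z$ acts by $\kappa$ on every composition factor of $\cM$. So $\Sigma\subset\LS_\kappa$ by Lemma \ref{lem:components} (i). By Lemma \ref{lem:components} (ii) and Theorem \ref{thm:GR} (ii), we have $CC(\cF_\tau)=CC(\cF_\sigma)$ for all $\tau\in\Sigma$. Now \eqref{eq:average} becomes
\begin{equation}
c\cdot CC(\cF_\sigma)^0=d\,[\Nilp]^0,\qquad c=\sum_{\tau\in\Sigma}\frac{\dim W_\tau}{|\Gamma_\tau|}.
\end{equation}
By Theorem \ref{thm:GR} (iii), the Kostant component $\Lambda$ has multiplicity $1$ in both $CC(\cF_\sigma)$ and $[\Nilp]=CC(\cF_{\sigma_0})$. Therefore $c=d$, and $\chi(\cF_\sigma)^0=\nu^0$.

Finally, let $\delta\in\pi_1(G)$. Choose an irreducible representation $V$ of $\Gd$ such that $H_V$ translates the components of $\Bun_G$ by $\delta$. By \eqref{eq:tensor} and \eqref{eq:eigen},
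\begin{equation}
\dim V\cdot\chi(\cF_\sigma)^\delta=T_V\bigl(\chi(\cF_\sigma)^0\bigr)=T_V\nu^0=\dim V\cdot\nu^\delta.
\end{equation}
So $\chi(\cF_\sigma)=\nu$ on all of $\Bun_G$. By Theorem \ref{thm:index}, this is \eqref{eq:main}.
\end{proof}

We have seen in particular that the Euler characteristics of the stalks of $\cF_\sigma$ do not depend on $\sigma$. At a general bundle they can be computed explicitly.

\begin{corollary}\label{cor:rank}
Let $d_1,\dots,d_r$ be the degrees of the basic invariant polynomials on $[\g,\g]$. For every irreducible $\sigma$, the generic rank of $\cF_\sigma$ on each component of $\Bun_G$ is
\begin{equation}
\prod_{i=1}^rd_i^{(2d_i-1)(g-1)}.
\end{equation}
\end{corollary}

\begin{proof}
The generic rank is the coefficient of the zero section in $CC(\cF_\sigma)=[\Nilp]$. As in the proof of Proposition \ref{prp:exists}, this coefficient can be computed for the semisimple group $G/Z(G)^\circ$. So we assume that $G$ is semisimple. By Theorem \ref{thm:flat}, for a general bundle $\cP$ the space $H^0(X,\g_\cP\otimes\omega)$ has dimension $N$ and meets $\Nilp$ only at the origin. The intersection is defined by $N$ homogeneous equations. The $i$-th basic invariant contributes $h^0(\omega^{d_i})=(2d_i-1)(g-1)$ of them, each of degree $d_i$. Its length is the product of these degrees.
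\end{proof}

\begin{example}
Let $G=Sp_{2n}$, so that $\Gd=SO_{2n+1}$. The stack $\LS$ has two components, distinguished by the second Stiefel--Whitney class $w_2$. The two characters of $Z=\{\pm1\}$ are obtained from the trivial and the standard representation of $G$. The case $w_2=0$ of \eqref{eq:main} is due to Gaitsgory and Raskin, and the case $w_2\neq0$ is new for $n\geq2$. For $n=2$ and $g=2$, every irreducible $SO_5$-local system has an eigensheaf of generic rank $2^3\cdot4^7=2^{17}$.
\end{example}

\begin{remark}
Theorem \ref{thm:main} concerns the whole eigensheaf. When $\Gamma_\sigma$ is non-trivial, $\cF_\sigma^0$ has several simple summands, and our argument does not determine how $[\Nilp]^0$ is divided among them.
\end{remark}

\end{document}
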